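\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\HH{{\mathcal H}}
\def\QQ{{\mathcal Q}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\GG{{\mathcal G}}
\def\St{{\mathcal S}}
\def\Al{{\mathfrak A}}
\def\RR{{\mathbb R}}
\def\Ad{\mathrm{Ad}\,}
\def\supp{\mathrm{supp}\,}
\def\eps{\varepsilon}
\def\inv{^{-1}}
\def\QED{\hspace*{\fill}Q.E.D.\par\medskip}
\newcommand{\state}[2]{\par\medskip\noindent{\bf #1:} {\sl #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof:} }

\title{\bf How to leave the critical point\\[2mm]
\large -- relevant perturbations of two-dimensional conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every two-dimensional conformal net with discrete spectrum, perturbed by a scalar field of scaling dimension less than one, gives rise to a local Poincar\'e covariant quantum field theory with a vacuum state, at any value of the coupling.
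\end{abstract}

\section{Introduction}

In \cite{LR}, Longo and Rehren compared a conformal field theory (CFT) on a halfspace with its counterpart without boundary. The two theories have different Hamiltonians and ground states, but the same local algebras. One passes between them by means of a single local algebra and the semigroup of conformal maps of its double cone into itself. A state on this algebra becomes a vector in the Hilbert space of the other theory, the semigroup determines the Hamiltonian there, and symmetries are lifted by cocycles. The second vacuum also appears in the limit where the boundary recedes to infinity.

We apply this idea to another pair of theories: a CFT, and its perturbation by a scalar field $\phi$ of scaling dimension $d$, with the formal Hamiltonian
\begin{equation}\label{formal}
H=H_0+\lambda\int\phi(0,x)\,dx .
\end{equation}
Since the work of Zamolodchikov \cite{Z}, this has been the standard way to specify a two-dimensional theory away from criticality, and it underlies widely used numerical methods \cite{YZ}. The problem is to show that (\ref{formal}) defines a relativistic quantum field theory.

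The known constructions use special features of the unperturbed theory. The $P(\varphi)_2$ models \cite{GJ,CJ} and the sine-Gordon model \cite{F,BFR} start from a free field. The Ising field theory in a magnetic field has been obtained from the lattice \cite{CGN,CJN}. The integrable models of \cite{Le} start from a scattering matrix. For conformal nets, J\"akel and Tanimoto \cite{JT} proposed a construction based on (\ref{formal}) in de Sitter space. They showed in a $U(1)$ current model that the perturbing operators are densely defined, and left the existence of the perturbed net open. To our knowledge, no construction has been available for a general CFT, or even for the unitary minimal models as a class.

\medskip

We solve the problem for $0<d<1$, which is the whole range in which the perturbation can be bounded as a form by $H_0$. The CFT is any diffeomorphism covariant net whose conformal Hamiltonian has discrete spectrum with finite multiplicities. Rationality, integrability and small coupling are not required. For each $\lambda\in\RR$ we obtain a local Poincar\'e covariant net on Minkowski space with the dynamics (\ref{formal}) (Thm.~1), and an invariant state satisfying the spectrum condition (Thm.~2). As in \cite{LR}, the new theory has the local algebras of the old one. We do not treat $1\le d<2$, where counterterms are needed.

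\medskip

The first difficulty is that the new vacuum has infinite total energy with respect to $H_0$. For perturbations of a free field, Glimm and Jaffe \cite{GJ} used local number operators to show that it is nevertheless normal on the old local algebras. A general CFT has no number operators. Instead, we restrict a state to one local algebra and represent it by a vector in the natural cone. The semigroup of \cite{LR} acts on this cone as the heat semigroup of the conformal Hamiltonian. It follows that the {\em total} conformal energy of the vector is bounded by the {\em local} energy of the state. Applied at all scales, the same estimate constructs $\phi$ from bounded observables and gives the energy bound needed to define (\ref{formal}). This is the subject of Sect.~3, after an example in Sect.~2.

The second difficulty is Lorentz symmetry, which is not visible in (\ref{formal}). In Sect.~4 we confine the interaction to a bounded region and prove a Ward identity. The Poincar\'e transformations of the CFT then lift, by cocycles, to the perturbed theory, and their local action does not depend on where the interaction ends. This step follows the pattern of the algebraic adiabatic limit \cite{BF}. In Sect.~5 we find the vacuum by minimizing the energy density. Three appendices supply auxiliary computations.

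\section{Example}

We begin with the models to which (\ref{formal}) is most often applied, and with the origin of the bound $d<1$.

Take the Virasoro net with $c=1-6/m(m+1)$, $m\ge3$, and the two-dimensional net associated in \cite{LR} with its trivial chiral extension. The Hilbert space is a finite sum $\bigoplus_h\HH_h\otimes\HH_h$, so the conformal Hamiltonian has discrete spectrum with finite multiplicities. Each summand contributes a scalar field of dimension $2h$. Among these dimensions are
\begin{equation}
d_{2,2}=\frac{3}{2m(m+1)},\qquad d_{1,2}=\frac{m-2}{2(m+1)},\qquad d_{2,1}=\frac{m+3}{2m}.
\end{equation}
The first two are less than 1 for all $m$, and the third for $m\ge4$. Our results therefore cover the Ising model in a magnetic field ($d=\frac18$), the thermal and both magnetic perturbations of the tricritical Ising model ($d=\frac15,\frac3{40},\frac78$), and their analogues for every $m$.

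The two-point function of a scalar field of dimension $d$ has the spectral measure
\begin{equation}\label{KL}
\mathrm{const}\cdot(E^2-p^2)^{d-1}\,dE\,dp\qquad(E>|p|).
\end{equation}
For the field $\phi(f)$ smeared in space at time zero, this gives
\begin{equation}
\|(H_0+1)^{-s}\phi(f)\Omega\|^2=\mathrm{const}\int dp\,|\hat f(p)|^2\int_{|p|}^\infty\frac{(E^2-p^2)^{d-1}}{(E+1)^{2s}}\,dE ,
\end{equation}
which is finite precisely if $d<s+\frac12$. Thus $\phi(f)\Omega$ is a vector only for $d<\frac12$, and we have to work with quadratic forms. A form bound $\pm\phi(f)\le C(H_0+1)$ requires finiteness at $s=\frac12$, hence $d<1$. We shall see that this necessary condition is sufficient.

The infrared behavior can be anticipated by scaling. If a homogeneous state has conformal energy density $e$ and $\langle\phi\rangle=\Phi$, its dilates have the perturbed energy density $s^2e+s^d\lambda\Phi$. At a minimum one should therefore find $2e+d\lambda\Phi=0$ and $|\Phi|\sim|\lambda|^{d/(2-d)}$. For the Ising model this is the magnetization exponent $\frac1{15}$. Both relations will be proved in Sect.~5, where the first one is the reason for the Lorentz invariance of the vacuum.

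\section{Reconstruction of the field}

Let $B$ be a local conformal net on two-dimensional Minkowski space in the sense of \cite{KL}, on a Hilbert space $\HH$ with a unique vacuum vector $\Omega$. Thus $B$ extends to the Einstein cylinder and is covariant under a projective positive-energy representation $U$ of the conformal diffeomorphisms, and $U(\gamma)$ commutes with $B(O)$ if $\gamma$ acts trivially on the double cone $O$.

For a bounded open interval $I$ of the line $t=0$, let $O_I$ be the double cone with base $I$, and $B(I)=B(O_I)$. Let $\Al$ be the C*-algebra generated by all $B(I)$. We put $x^\pm=x\pm t$ and $\partial_\pm=\frac12(\partial_x\pm\partial_t)$. Time translations, space translations and dilations act by $\alpha_t$, $\tau_x$ and $\delta_r=\delta^+_r\delta^-_r$, where $\delta^\pm_r$ corresponds to $x^\pm\mapsto rx^\pm$. By dilation covariance, $B(I)$ is generated by the algebras of the relatively compact subintervals of $I$, and is the intersection of the algebras of the intervals containing $\overline I$.

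Let $T_\pm$ be the chiral components of the stress-energy tensor, and $T=T_++T_-$. The unitaries $e^{isT_\pm(f)}$ implement the flow of $\pm f(x^\pm)\partial_\pm$, and belong to $B(I)$ if $\supp f\subset I$. With $P_\pm=T_\pm(1)$, the generators of $\alpha_t$ and $\tau_x$ are $H_0=P_++P_-$ and $P_+-P_-$. The conformal Hamiltonian is
\begin{equation}
L=L_++L_-\ge\tfrac12H_0,\qquad L_\pm=T_\pm\big(\tfrac12(1+x^2)\big).
\end{equation}
{\em Our only further assumption is that $L$ has compact resolvent.}

\medskip

We use the following facts \cite{GW,FH}. For every smooth real vector field $f\partial_x$ on the compactified line, $T_\pm(f)$ and $T(f)$ are essentially selfadjoint on $\DD=C^\infty(L)$, and $\DD$ is invariant under $U$. If a compactly supported diffeomorphism $\gamma$ acts on $x^\pm$, and $w=\gamma'\circ\gamma\inv$, then on $\DD$
\begin{equation}\label{trafo}
U_\pm(\gamma)P_\pm U_\pm(\gamma)^*=T_\pm(w)+\frac{c_\pm}{48\pi}\int\frac{w'^2}{w}\,dx .
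\end{equation}
If $f\ge0$ is a constant plus a test function, the quantum energy inequality reads
\begin{equation}\label{qei}
T_\pm(f)\ge-\frac{c_\pm}{48\pi}\int\frac{f'^2}{f}\,dx ,\qquad\hbox{where}\quad \frac{f'^2}f\le2\|f''\|_\infty .
\end{equation}

Let $\QQ$ be the form domain of $H_0$, with norm $\|(H_0+1)^{1/2}\xi\|$ and dual $\QQ^*\supset\HH$. We write $|X|\le Y$ for the form inequalities $\pm X\le Y$. Constants $C$ may change from line to line. For real $f$ supported in a fixed compact set, (\ref{qei}) applied to $\|f\|_\infty\pm f$ gives
\begin{equation}\label{Tbound}
|T_\pm(f)|\le C\|f\|_{C^2}(H_0+1).
\end{equation}
By (\ref{trafo}) and (\ref{Tbound}), $e^{isT_\pm(f)}$ is a locally bounded group on $\QQ$. It is weakly, hence strongly, continuous there, and strongly differentiable as a map into $\QQ^*$. So if $A$ and $A^*$ preserve $\QQ$, the derivative of $\Ad e^{isT_\pm(f)}(A)$ between vectors of $\QQ$ is the form commutator $i[T_\pm(f),A]$. Recall also that $A$ preserves the domain of a semibounded selfadjoint operator $X$, and by interpolation its form domain, if $\Ad e^{isX}(A)$ is norm differentiable.

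\medskip

We now fix the reference algebra $M=B(I_0)$, $I_0=(-1,1)$. Let $\Delta$ and $J$ be its modular operator and conjugation for $\Omega$, and
\begin{equation}
\iota(m)=\Delta^{1/4}m\Omega\qquad(m\in M).
\end{equation}
Then $J\iota(m)=\iota(m^*)$ and $\|\iota(m)\|^2\le\|m\Omega\|\|m^*\Omega\|$, and the closure of $\iota(M_+)$ is the natural cone. Consider the four positive M\"obius generators
\begin{equation}
Y=T_\pm(q),\qquad q=(1-x)^2\quad\hbox{or}\quad q=(1+x)^2 ,
\end{equation}
whose sum is $4L$. For each of them, one of the two semigroups $\Ad e^{isY}$, $\Ad e^{-isY}$ ($s\ge0$) maps $M$ into itself. We call it $\vartheta_s$. The following identities are essentially those of \cite{BDL}.

\state{Lemma 1}{For $m\in M$, $s\ge0$ and $0<r\le1$, one has $\iota(\vartheta_s(m))=e^{-sY}\iota(m)$ and $\iota(\delta^\pm_r(m))=r^{L_\pm}\iota(m)$. In particular, $J$ commutes with $Y$ and $L_\pm$.}

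\pf If $\vartheta_s=\Ad e^{\pm isY}$, Borchers' theorem \cite{Bo} gives $\Delta^{it}Y\Delta^{-it}=e^{\mp2\pi t}Y$. Hence $\Delta^{it}\vartheta_s(m)\Omega=\exp(\pm ise^{\mp2\pi t}Y)\Delta^{it}m\Omega$. Both sides continue analytically to the strip $-\frac12<\mathrm{Im}\,t<0$, and $t=-i/4$ yields the first identity. The second follows by the Trotter formula, because $-4x=(1-x)^2-(1+x)^2$ is the sum of the two inward vector fields. \QED

Fix a test function $0\le\chi\le1$ equal to 1 near $\overline{I_0}$. Put $G=T(\chi)+C_\chi$, with a constant such that $G\ge1$, and
\[
\|\xi\|_G=\|G^{1/2}\xi\|,\qquad\|\xi\|_L=\|(L+1)^{1/2}\xi\| .
\]
Let $|\xi|$ be the vector in the natural cone that induces the same functional on $M$ as $\xi$. It depends continuously on $\xi$ \cite{H}.

\state{Proposition 1}{$\|\,|\xi|\,\|_L\le C\|\xi\|_G$ for all $\xi$ in the form domain of $G$.}

The proof combines a Beurling--Deny inequality, of the kind familiar for noncommutative Dirichlet forms \cite{Ci}, with the optimization over diffeomorphisms used in \cite{FH}. The least null energy among the purifications of a given state has been studied in \cite{CF,BCS}. Here we need one purification that is good for all four generators.

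\medskip

\pf Write $\xi=u\xi_0$ in polar form, with $\xi_0$ in the natural cone and $u\in M$ a partial isometry whose initial projection is the support of $\xi_0$. Then $|\xi|=uJuJ\xi_0$. The standard Hilbert space of $M_2(M)$ is $M_2(\HH)$, and its natural cone is the closure of the entrywise image of $M_2(M)_+$ under $\iota$. The cone contains
\[
X_\pm=\begin{pmatrix}|\xi|&\pm\xi\\ \pm J\xi&\xi_0\end{pmatrix},
\]
because these vectors arise from $\mathrm{diag}(\xi_0,0)$ by left multiplication with $\left(\begin{smallmatrix}u&0\\ \pm1&0\end{smallmatrix}\right)$ and right multiplication with its adjoint. By Lemma~1, the entrywise action of $e^{-sY}$ preserves the cone. By selfduality,
\[
0\le(X_+,e^{-sY}X_-)\le(|\xi|,e^{-sY}|\xi|)+\|\xi\|^2-2(\xi,e^{-sY}\xi).
\]
The right side vanishes at $s=0$. Dividing by $s$ and letting $s\to0$, we get
\begin{equation}\label{BD}
(|\xi|,Y|\xi|)\le2(\xi,Y\xi).
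\end{equation}

Let $\xi\in\DD$. If $\gamma$ is trivial near $\overline{I_0}$, then $U_\pm(\gamma)$ commutes with $M$, so we may replace $\xi$ by $U_\pm(\gamma)^*\xi$ on the right side of (\ref{BD}) alone. It is shown in App.~A that
\begin{equation}\label{opt}
\inf_\gamma\big(\xi,U_\pm(\gamma)YU_\pm(\gamma)^*\xi\big)\le(\xi,T_\pm(\chi q)\xi)+C\|\xi\|^2 .
\end{equation}
This is at most $C\|\xi\|_G^2$, by (\ref{qei}) and $\chi q\le C\chi$. The form sum of the four generators is $4L$, since $\DD$ is a core for $L$. This proves the claim on $\DD$. It extends to the form domain of $G$ by the lower semicontinuity of $\|\cdot\|_L$. \QED

A state $\psi$ on $\Al$ is {\em locally normal} if it is normal on each $B(I)$. Then $\psi(T(f))\in(-\infty,\infty]$ is defined by the spectral theorem for all test functions $f\ge0$. If these numbers are finite, we say that $\psi$ has {\em locally finite energy}.

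\state{Corollary 1}{A state of locally finite energy is given on each $B(I)$ by a vector in $\QQ$. If each $\psi(T(f))$ is bounded on a set of such states, their restrictions to $B(I)$ lie in a norm compact set of normal states.}

\pf By covariance, let $I=I_0$. The local algebras are in standard form, so $\psi$ is a vector state on the algebra of an interval containing $\supp\chi$. Apply Prop.~1, and note that $\|\cdot\|_L$-balls are compact in $\HH$ and contained in $\QQ$. \QED

To use Prop.~1 at small scales, we need the following bound for a compact interval $K$ and $r\le1$:
\begin{equation}\label{avg}
\int_K\tau_x\delta_r(G)\,dx\le C(r^2H_0+1).
\end{equation}
Indeed, the left side is $r^2T(k_r)+C$ with $k_r(y)=r\inv\int_K\chi((y-x)/r)\,dx$. Since $\|k_r''\|_\infty\le Cr^{-2}$, the bound follows from (\ref{qei}) applied to $\int\chi-k_r\ge0$.

Call $b\in M$ {\em irrelevant} if $\iota(b)$ is orthogonal to all eigenvectors of $L$ with eigenvalue less than 2.

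\state{Lemma 2}{For eigenvectors $w,w'$ of $L$ there is a constant $C$ such that $|(w,\tau_x\delta_r(b)w')|\le Cr\|b\|$ for all irrelevant $b$, $|x|\le\frac14$ and $r\le\frac12$.}

\pf Put $[m]=(\|m\|\,\|\iota(m)\|)^{1/2}$. In the Haagerup spaces $L^p(M)$, with $h$ the density of the vacuum state, $\iota(m)=h^{1/4}mh^{1/4}$. Complex interpolation \cite{Ko} gives $\|h^{1/8}mh^{1/8}\|_4\le[m]$. H\"older's inequality for three such factors and the factor $h^{1/4}$ yields
\begin{equation}\label{hoelder}
|(\iota(m_1),m\,\iota(m_2))|\le[m_1]\,[m]\,[m_2].
\end{equation}
Let $Lw=Ew$. Since $\iota(M)$ is dense and the spectral subspace $L\le2E+2$ is finite-dimensional, there is $m\in M$ such that $\iota(m)-w$ is orthogonal to this subspace. For $m_n=2^{nE}\delta_{2^{-n}}(m)$, Lemma~1 gives $\iota(m_n)\to w$ and $[m_{n+1}-m_n]\le C2^{-n}$. Expanding $w$ and $w'$ in telescopic series, we obtain from (\ref{hoelder}) that $|(w,yw')|\le C[y]$ for all $y\in M$.

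For $|x|\le\frac14$, $\tau_x\delta_{1/2}$ is an endomorphism of $M$ preserving $\|m\Omega\|$ and $\|\Delta^{1/2}m\Omega\|=\|m^*\Omega\|$. By interpolation,
\begin{equation}\label{Cx}
C_x:\ \iota(m)\mapsto\iota(\tau_x\delta_{1/2}(m))
\end{equation}
is a contraction. For $y=\tau_x\delta_r(b)$ we thus have $\|\iota(y)\|\le\|(2r)^L\iota(b)\|\le4r^2\|b\|$, and $[y]\le2r\|b\|$. \QED

\state{Proposition 2}{For every $0<\theta<1$ there is a constant $C$ such that, for irrelevant $b$ and $r\le\frac12$,
\[
\int_{|x|\le1/4}|(\xi,\tau_x\delta_r(b)\eta)|\,dx\le C\,r^\theta\,\|b\|\,\|\xi\|_G\|\eta\|_G .
\]}

\pf Let $\|b\|=1$. Denote the integral by $F_r(\xi,\eta)$, and let $N(r)\le1$ be the best constant in $F_r(\xi,\eta)\le N(r)\|\xi\|_L\|\eta\|_L$. The operators $\tau_x\delta_r(b)$ belong to $M$, so $F_r(\xi,\xi)=F_r(|\xi|,|\xi|)$. By Prop.~1, polarization and homogeneity,
\begin{equation}\label{NG}
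F_r(\xi,\eta)\le CN(r)\|\xi\|_G\|\eta\|_G .
\end{equation}
We bound $N(r)$ by a recursion in the scale, in the manner of a Lasota--Yorke inequality \cite{LY}. Let $\rho\le1$ and $r\le\rho/2$, and let $U_x$ be the M\"obius unitary implementing $\tau_x\delta_\rho$. Use $\tau_{x+\rho y}\delta_r=\tau_x\delta_\rho\tau_y\delta_{r/\rho}$ and average over $|y|\le\frac14$. Then (\ref{NG}), the Cauchy--Schwarz inequality and (\ref{avg}) give
\begin{align}
F_r(\xi,\eta)&\le2\int_{|x|\le1/2}F_{r/\rho}(U_x^*\xi,U_x^*\eta)\,dx\nonumber\\
&\le CN(r/\rho)\,\big(\rho\|\xi\|_L+\|\xi\|\big)\big(\rho\|\eta\|_L+\|\eta\|\big),\label{rec}
\end{align}
with $C$ independent of $\rho$.

Let $\Pi$ be the finite-rank spectral projection for $L\le\rho^{-2}$. We estimate $F_r(\Pi\xi,\Pi\eta)$ by Lemma~2. We estimate $F_r((1-\Pi)\xi,\eta)$ and $F_r(\Pi\xi,(1-\Pi)\eta)$ by (\ref{rec}), using $\|(1-\Pi)\xi\|\le\rho\|\xi\|_L$. The result is
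\[
N(r)\le C_\rho\,r+C_0\,\rho\,N(r/\rho),
\]
where $C_0$ is independent of $\rho$. Fix $\rho$ such that $C_0\rho\le\frac12\rho^\theta$. Then $n(r)=r^{-\theta}N(r)$ satisfies $n(r)\le C_\rho+\frac12n(r/\rho)$ and is bounded on $[\rho/2,\frac12]$. Hence it is bounded, uniformly in $b$. \QED

The perturbation is specified by a nonzero vector $v$ with
\begin{equation}\label{v}
L_+v=L_-v=\tfrac d2\,v,\qquad Jv=v,\qquad0<d<1 .
\end{equation}
The condition $Jv=v$ makes the field hermitean; by Lemma~1, every joint eigenspace is spanned by such vectors. As in \cite{FJ}, we obtain the field by contracting a bounded observable to a point.

The elements of $M$ that are localized in relatively compact subintervals of $I_0$, and are smooth in norm under translations and chiral dilations, form a weakly dense $*$-algebra. Hence we can choose such an element $a=a^*$ with $\iota(a)-v$ orthogonal to the spectral subspace $L<2$. For bounded real functions $f$ of compact support, put
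\begin{equation}
\phi_r=r^{-d}\delta_r(a),\qquad\phi_r(f)=\int f(x)\,\tau_x(\phi_r)\,dx .
\end{equation}
We fix $0<\nu<1-d$.

\state{Corollary 2}{As $r\to0$, $\phi_r(f)$ converges to a symmetric form $\phi(f)$ on $\QQ$ that does not depend on the choice of $a$. If $\supp f\subset[-\frac14,\frac14]$, then
\begin{equation}\label{approx}
|\phi(f)-\phi_r(f)|\le Cr^\nu\|f\|_\infty\,G .
\end{equation}
For $f$ supported in any fixed compact set, the same holds with $H_0+1$ in place of $G$. Moreover, for every $\eps>0$ and uniformly in $r\le\frac12$,
\begin{equation}\label{inf}
|\phi_r(f)|\le\|f\|_\infty(\eps H_0+C_\eps).
\end{equation}}

\pf For $\frac12\le s\le1$ we have $\phi_{sr}-\phi_r=r^{-d}\delta_r(b_s)$, where $b_s=s^{-d}\delta_s(a)-a$ is irrelevant by Lemma~1. Apply Prop.~2 with $\theta=d+\nu$ and sum over dyadic scales. Two choices of $a$ differ by an irrelevant element, so they give the same limit. For general $f$, cut the support into pieces and use translations and (\ref{Tbound}). Finally, (\ref{inf}) follows by comparison with the bounded operator $\phi_{r_0}(f)$ for a small fixed $r_0$. \QED

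In App.~C we check that $\phi$ is nonzero and corresponds to the vector $v$.

\section{Reconstruction of the Poincar\'e symmetry}

Let $g(t,x)$ be a smooth real function whose support is bounded in $x$, and $g_t=g(t,\cdot)$. Let $V_g^r(t,s)$ be the unitary propagator of $H_0+\phi_r(g_t)$. In the interaction picture it is a Dyson series in the operators $\alpha_t(\phi_r(g_t))$. Since $a$ is smooth, these are bounded and norm continuous in $t$ also as operators on $\QQ$. Solutions with initial value in $\QQ$ are therefore $C^1$ in $\QQ$ in the interaction picture, which justifies the differentiations below. We write $I^\rho$ for the $\rho$-neighborhood of $I$.

\state{Lemma 3}{(i) As $r\to0$, $V_g^r(t,s)$ converges strongly on $\HH$ and on $\QQ$ to a unitary propagator $V_g(t,s)$, which is strongly continuous in $t$ on both spaces. The norms on $\QQ$ are uniformly bounded for bounded times and for $g$ bounded in $C^1$ with fixed spatial support. As forms on $\QQ$,
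\begin{equation}\label{duh}
V_{g+h}(t,s)-V_g(t,s)=-i\int_s^tV_{g+h}(t,u)\,\phi(h_u)\,V_g(u,s)\,du .
\end{equation}
(ii) If $g$ does not depend on $t$, then $V_g(t,s)=e^{-i(t-s)H}$, where the form sum $H=H_0+\phi(g)$ is selfadjoint and bounded below, with form domain $\QQ$.\\[1mm]
(iii) For $A\in B(I)$, the operator $V_g(t,s)^*AV_g(t,s)$ belongs to $B(I^{|t-s|})$. It does not change if one adds to $g$ a function whose support contains no point $(u,x)$ with $u$ between $s$ and $t$ and $\mathrm{dist}(x,I)\le|t-u|$.}

\pf (i) Along a regularized solution with initial value $\xi\in\QQ$,
\begin{equation}\label{energy}
\big\langle H_0+\phi_r(g_t)\big\rangle_t=\big\langle H_0+\phi_r(g_s)\big\rangle_s+\int_s^t\big\langle\phi_r(\dot g_u)\big\rangle_u\,du .
\end{equation}
With (\ref{inf}) and Gronwall's inequality, this gives the bounds on $\QQ$, uniformly in $r$. Duhamel's formula and Cor.~2 then give
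\[
|(\eta,(V^r_g-V^{r'}_g)\xi)|\le C(r^\nu+r'^\nu)\|\eta\|_\QQ\|\xi\|_\QQ .
\]
Taking $\eta=(V_g^r-V_g^{r'})\xi$ proves convergence in $\HH$, locally uniformly in time, and hence weak convergence in $\QQ$.

The terms of (\ref{energy}) containing $\phi_r$ converge, because $\phi$ is a limit in form norm of bounded operators. By lower semicontinuity of $\langle H_0\rangle$, the limit satisfies (\ref{energy}) with ``$\le$''. Exchanging $s$ and $t$ gives equality. So $\langle H_0\rangle_t$ converges to its value in the limiting solution and is continuous in $t$. This turns weak convergence and weak continuity in $\QQ$ into strong ones. Formula (\ref{duh}) is the limit of its regularized version.

(ii) By (\ref{inf}) the form is closed and semibounded on $\QQ$, and by Cor.~2 the regularized Hamiltonians converge in the norm resolvent sense.

(iii) This is proved in App.~B. \QED

\state{Lemma 4}{Let $f(t,x)$ be smooth and real, with bounded support on bounded time intervals. In the vectors $V_g(t,0)\xi$, $\xi\in\QQ$, one has the Ward identity
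\begin{equation}\label{ward}
\frac{d}{dt}\Big\langle T_\pm(f)+\tfrac12\phi(fg)\Big\rangle=\Big\langle T_\pm(\dot f\mp f')\pm\phi\big(\partial_\pm(fg)-\tfrac d2f'g\big)\Big\rangle ,
\end{equation}
where $f'=\partial_xf$ and all functions are taken at time $t$.}

\pf We first compute $i[T_\pm(f),\phi_r(g)]$ at a fixed time. For each $x$, we have $T_\pm(f)=\tau_x\delta_r(T_\pm(k))$ with
\[
k(y)=r\inv f(x+ry)=r\inv f(x)+f'(x)\,y+r\,k_{x,r}(y).
\]
In the commutator with $a$ we may multiply $k$ by a test function $\chi_1$, supported in $I_0$ and equal to 1 near the localization of $a$. The functions $\chi_1k_{x,r}$ are bounded in $C^2$. We treat the three terms of $k$ in turn.

The constant term contributes
\[
\int f(x)g(x)\,i[P_\pm,\tau_x(\phi_r)]\,dx=\tfrac i2[H_0,\phi_r(fg)]\mp\tfrac12\phi_r((fg)').
\]

For the linear term, $i[T_\pm(\chi_1y),a]=\pm a_\pm$, where $a_\pm=\partial_s\delta_s^\pm(a)|_{s=1}$. By Lemma~1, $\iota(a_\pm)=L_\pm\iota(a)$, so that $a_\pm-\frac d2a$ is irrelevant. By Prop.~2 the contribution is $\pm\frac d2\phi_r(f'g)$, up to an error bounded by $Cr^\nu(H_0+1)$.

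For the remainder, (\ref{qei}) gives $|T_\pm(\chi_1k_{x,r})|\le CG$. The operator $a$ preserves the form domain of $G$, because $\Ad e^{isG}(a)=\alpha_s(a)$ for small $s$. Hence $|i[T_\pm(\chi_1k_{x,r}),a]|\le CG$, and by (\ref{avg}) the contribution is bounded by $Cr^{1-d}(H_0+1)$.

Next, the antisymmetry of the commutator gives
\[
[\phi_r(g),\phi_r(fg)]=\tfrac12\iint g(x)g(y)\big(f(y)-f(x)\big)\,[\tau_x(\phi_r),\tau_y(\phi_r)]\,dx\,dy .
\]
By locality only $|x-y|<2r$ contributes, so the norm is $O(r^{2-2d})$.

Now differentiate $\langle T_\pm(f)+\frac12\phi_r(fg)\rangle$ along the regularized evolution, using $i[H_0,T_\pm(f)]=\mp T_\pm(f')$. The terms with $[H_0,\phi_r(fg)]$ cancel. What remains is (\ref{ward}) for $\phi_r$, with errors that vanish in form norm as $r\to0$. Integrate over time and pass to the limit by Lemma~3(i). \QED

From now on $g$ has compact support. Choose $t_0<0<t_1$ such that the support lies between these times, and put
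\begin{equation}
W_g=V_g(0,t_0)e^{-it_0H_0},\qquad W'_g=V_g(0,t_1)e^{-it_1H_0},\qquad S(g)=W_g'^*W_g .
\end{equation}
These unitaries and their adjoints preserve $\QQ$. By the Dyson series, they belong to $B(O)$ if $\supp g\subset O$.

For an ``incoming'' vector $\zeta\in\QQ$, let the distributions $\Phi(t,x)$ and $e_\pm(t,x)$ be the expectation values of $\phi(x)$ and $T_\pm(x)$ in $V_g(t,0)W_g\zeta$. Put $\Theta_\pm=e_\pm+\frac d4g\Phi$. For $f$ of compact support, the time integral of (\ref{ward}) says that
\begin{equation}\label{cons}
\partial_\mp\Theta_\pm=\tfrac12\,g\,\partial_\pm\Phi-\tfrac d4\,\partial_\pm(g\Phi).
\end{equation}
We also write $\int h\Phi=(\zeta,\Phi_g(h)\zeta)$. By (\ref{duh}),
\begin{equation}\label{bog}
\partial_s S(g+sh)\big|_{s=0}=-iS(g)\Phi_g(h).
\end{equation}
For $\kappa$ in the connected Poincar\'e group, let $\kappa g=g\circ\kappa\inv$.

\state{Proposition 3}{(i) $U(\kappa)S(g)U(\kappa)^*=S(\kappa g)$, and $U(\kappa)\Phi_g(h)U(\kappa)^*=\Phi_{\kappa g}(\kappa h)$.\\[1mm]
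(ii) Let $\kappa$ be the boost $x^\pm\mapsto e^{\pm s}x^\pm$. If $(g,\zeta)$ is replaced by $(\kappa\inv g,U(\kappa)^*\zeta)$, then $\Phi$ becomes $\Phi\circ\kappa$, and $\Theta_\pm$ becomes $e^{\pm2s}\,\Theta_\pm\circ\kappa$.}

\pf (i) For translations this holds by construction. Let $f$ be a test function of $x^\pm$, and put $X=T_\pm(f)$ and $Dg=\pm(\partial_\pm(fg)-\frac d2f'g)$. Since $\dot f\mp f'=0$, integration of (\ref{ward}) from $t_0$ to $t_1$ gives
\[
S(g)^*XS(g)-X=\Phi_g(Dg).
\]
Let $g^s$ solve the transport equation $\partial_sg^s=-Dg^s$ with $g^0=g$. By (\ref{duh}), $\partial_sS(g^s)=i[X,S(g^s)]$ between vectors of $\QQ$. Therefore $e^{-isX}S(g^s)e^{isX}$ is constant. The product rule applies here because the difference quotients of $e^{isX}\xi$ converge strongly in $\QQ^*$, while $S(g^s)$ and its adjoint are weakly continuous on $\QQ$.

The boosts are generated by $x^+\partial_+-x^-\partial_-$. On a given bounded region, a given boost therefore agrees with a product of two flows of the above kind, with $f(x^\pm)=x^\pm$ on a large interval. The terms with $f'$ cancel in this product, so that $g$ is transported to $\kappa g$. Since $S(g)$ is a local operator, the first claim follows. The second follows from (\ref{bog}).

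(ii) The claim for $\Phi$ is contained in (i). The difference $\Theta_\pm-(\zeta,T_\pm(x^\pm)\zeta)$ vanishes at early times, so it is the retarded solution of (\ref{cons}), whose right side has compact support. Under the replacement, the right side is composed with $\kappa$ and multiplied by $e^{\pm s}$, and inverting $\partial_\mp$ gives a second such factor. The subtracted term has the same transformation law. \QED

We lift $U(\kappa)$ to the perturbed theory by
\begin{equation}\label{Z}
Z(\kappa,g)=W_g\,U(\kappa)\,W_{\kappa\inv g}^*=W'_g\,U(\kappa)\,W_{\kappa\inv g}'^* .
\end{equation}
The two expressions agree by Prop.~3(i). They satisfy the cocycle identity $Z(\kappa\kappa',g)=Z(\kappa,g)Z(\kappa',\kappa\inv g)$.

\state{Lemma 5}{If $\kappa\overline{O_I}\subset O_K$, then $\Ad Z(\kappa,g)$ maps $B(I)$ into $B(K)$. This map depends only on the values of $g$ near $\overline{O_K}$.}

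\pf Fix $A\in B(I)$ and put $X_g=\Ad(U(\kappa)W^*_{\kappa\inv g})(A)$, so that the image of $A$ is $A_g=W_gX_gW_g^*$. By Lemma~3(iii), $X_{g+h}=X_g$ if $\supp h$ misses the causal past of $\kappa\overline{O_I}$. If in addition $\supp h\subset\{t>0\}$, then $A_{g+h}=A_g$. By the second expression in (\ref{Z}), $A_{g+h}=A_g$ holds as well if $\supp h\subset\{t<0\}$ misses the causal future of $\kappa\overline{O_I}$.

Let $\kappa\overline{O_I}\subset O_{K_1}$, and let $h$ vanish near $\overline{O_{K_1}}$. By a partition of unity in time, write $h=h_-+h_0+h_+$ with supports in $t<0$, $|t|<\eps$ and $t>0$. The terms $h_\pm$ have no effect, by the above. For small $\eps$ the support of $h_0$ is spacelike to $\overline{O_{K_1}}$, so it does not affect $X_g$. Hence
\begin{equation}\label{strip}
A_{g+h}=\Ad\big(V_{g+h_0}(0,-\eps)\,V_g(-\eps,0)\big)(A_g).
\end{equation}

Choose $K_1$ and $K_2$ with $\overline{K_1}\subset K_2$ and $\overline{K_2}\subset K$. Write $g=\tilde g+h$ with $\supp\tilde g\subset O_{K_2}$ and $h$ as above. Then $A_{\tilde g}\in B(K_2)$, because this algebra contains $W_{\tilde g}$, $\Ad U(\kappa)(W_{\kappa\inv\tilde g})$ and $\Ad U(\kappa)(A)$. By (\ref{strip}) and Lemma~3(iii), $A_g\in B(K_2^{2\eps})\subset B(K)$. For the second claim, use (\ref{strip}) with $K_1=K$. Since $A_g\in B(K)$ and $h_0$ is spacelike to $\overline{O_K}$, Lemma~3(iii) gives $A_{g+h}=A_g$. \QED

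Fix $\lambda\in\RR$. By Lemma~5 we may define, for $A\in B(I)$,
\begin{equation}\label{beta}
\beta_\kappa(A)=\Ad Z(\kappa,g)(A),\qquad B_\lambda(\kappa O_I)=\beta_\kappa(B(I)),
\end{equation}
where $g=\lambda$ on a sufficiently large bounded region.

\state{Theorem 1}{$\beta$ extends to an action of the connected Poincar\'e group on $\Al$, and $O\mapsto B_\lambda(O)$ is an isotonous, local and covariant net of von Neumann algebras on the double cones of Minkowski space. For local $A$, the map $\kappa\mapsto\beta_\kappa(A)$ is $\sigma$-weakly continuous. Space translations act by $\tau_x$. Time translations act on $A\in B(I)$ by
\begin{equation}\label{dyn}
\beta_t(A)=e^{itH}Ae^{-itH},\qquad H=H_0+\lambda\phi(f),
\end{equation}
for any real test function $f$ equal to 1 near the closure of $I^{|t|}$.}

\pf The group law follows from the cocycle identity, and the continuity from (\ref{duh}). For a space translation $Z(\kappa,g)=U(\kappa)$, and for a time translation $Z(\kappa,g)=V_g(t,0)^*$. With Lemma~3 this gives (\ref{dyn}).

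Every double cone has the form $\kappa O_I$, uniquely up to a space translation of $I$. So $B_\lambda$ is well defined and covariant. Isotony follows from Lemma~5 and inner continuity. Two spacelike separated double cones can be translated simultaneously into $O_{(-R,0)}$ and $O_{(0,R)}$ for large $R$. Locality therefore follows from isotony and the locality of $B$. \QED

\section{The vacuum}

Let $\St$ be the convex set of $\tau$-invariant states on $\Al$ of locally finite energy. It contains the conformal vacuum. By Cor.~1, $\psi\in\St$ is given on each $B(I)$ by a vector in $\QQ$. For $\supp f\subset I$, the expectation values of $T_\pm(f)$ and $\phi(f)$ do not depend on the choice of this vector. By invariance, they are $e_\pm(\psi)\int f$ and $\Phi(\psi)\int f$. With $e=e_++e_-$ and $\Theta_\pm=e_\pm+\frac d4\lambda\Phi$, the perturbed energy density is
\begin{equation}\label{E}
\EE=e+\lambda\Phi=\Theta_++\Theta_-+(1-\tfrac d2)\lambda\Phi .
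\end{equation}
Let $\GG$ be the set of minimizers of $\EE$ on $\St$, and $\GG_0$ its subset of $\beta_t$-invariant states.

\state{Lemma 6}{$\GG$ and $\GG_0$ are nonempty, convex and weak* compact.}

\pf By (\ref{approx}),
\[
|\Phi(\psi)-\psi(\phi_r)|\le Cr^\nu\psi(G),\qquad\psi(G)=e(\psi)\textstyle\int\chi+C_\chi\ge1 .
\]
For a small fixed $r$ this gives $\EE\ge\frac12e-C$. A weak* limit of states with bounded $e$ is locally normal by Cor.~1. The function $e$ is lower semicontinuous, since $\psi(G)$ is a supremum of expectation values of elements of $\Al$. Thus the sets $\{e\le C\}$ are compact. On each of them $\Phi$ is a uniform limit of continuous functions. This proves the claim for $\GG$.

Represent $\psi\in\St$ by $\xi\in\QQ$ on $B(K)$ for large $K$. Take $g=\lambda$ near $\overline{O_K}$ and $\zeta=W_g^*\xi$. Inside $O_K$, the vectors $V_g(t,0)\xi\in\QQ$ represent $\psi\circ\beta_t$. Hence $\psi\circ\beta_t\in\St$, and the distributions in (\ref{cons}) are, inside $O_K$, continuous functions of $t$ alone. Then (\ref{cons}) reads $\partial_t\Theta_\pm=-\frac12(1-\frac d2)\lambda\,\partial_t\Phi$, so that $\EE$ is conserved. Therefore $\beta_t$ preserves $\GG$, and the Markov--Kakutani theorem gives the claim for $\GG_0$. \QED

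\state{Lemma 7}{$\GG_0$ is invariant under boosts.}

\pf Let $\psi\in\GG_0$. The states $\psi\circ\delta_s$ belong to $\St$ and have $\EE=s^2e+s^d\lambda\Phi$. Minimality at $s=1$ gives
\begin{equation}\label{virial}
\Theta_++\Theta_-=e+\tfrac d2\lambda\Phi=0 .
\end{equation}
Let $\kappa$ be the boost with rapidity $s$. The state $\psi\circ\beta_\kappa$ is locally normal and translation invariant. Given $I$, choose $K$ with $\kappa\overline{O_I}\subset O_K$, and $\xi$, $g$, $\zeta$ as in the previous proof. On $B(I)$, $\psi\circ\beta_\kappa$ is given by
\[
Z(\kappa,g)^*\xi=W_{\kappa\inv g}\,U(\kappa)^*\zeta\in\QQ .
\]
So $\psi\circ\beta_\kappa\in\St$, and its densities are those of the pair $(\kappa\inv g,U(\kappa)^*\zeta)$ inside $O_I$. By Prop.~3(ii), (\ref{E}) and (\ref{virial}),
\[
\EE(\psi\circ\beta_\kappa)=\EE(\psi)+(e^{2s}-e^{-2s})\,\Theta_+(\psi).
\]
The left side is at least $\EE(\psi)$ for both signs of $s$. Hence $\Theta_+(\psi)=0$, and $\psi\circ\beta_\kappa\in\GG_0$. \QED

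The next statement is the counterpart of a standard fact about spin systems \cite{BKR}.

\state{Lemma 8}{Every $\psi\in\GG_0$ is a ground state: the generator of the time translations in its GNS representation is positive.}

\pf Let $A\in B(I)$, $\|A\|<1$, be smooth in norm under $\beta_t$, with derivative $\dot A$. Then so is $R=(1-A^*A)^{1/2}$. Choose $\ell$ and a test function $f\ge0$, equal to 1 near $\overline I$, such that $\sum_nf(x-n\ell)=1$. Put
\begin{equation}\label{trial}
\Gamma_0(X)=A^*XA+RXR,\qquad\Gamma=\prod_n\tau_{n\ell}\Gamma_0\tau_{-n\ell},\qquad
\psi'=\frac1\ell\int_0^\ell\psi\circ\Gamma\circ\tau_x\,dx .
\end{equation}
The factors of $\Gamma$ commute, and only finitely many of them act on each local algebra.

By (\ref{dyn}), the operators $A$, $A^*$ and $R$ preserve the form domain $\QQ$ of $H=H_0+\lambda\phi(f)$, and $[H,A]=-i\dot A$, $[H,R]=-i\dot R$. Thus the periodic state $\psi\circ\Gamma$ is locally a finite mixture of vector states from $\QQ$, and $\psi'\in\St$. Since $\supp f$ avoids the other translates of $\overline I$,
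\[
\ell\,\EE(\psi')=\psi\circ\Gamma_0\big(T(f)+\lambda\phi(f)\big).
\]
The form on the right differs from $H$ by $H_0-T(f)$. This difference commutes with $A$ and $R$, because $\Ad e^{itT(f)}=\alpha_t$ on $B(I)$ for small $t$. Using $A^*A+R^2=1$, we obtain
\[
0\le\ell\big(\EE(\psi')-\EE(\psi)\big)=-i\psi(A^*\dot A+R\dot R).
\]
Replace $A$ by $\eps A$. Then $R-1$ and $\dot R$ are $O(\eps^2)$, and $\psi(\dot R)=0$, so the second term is $O(\eps^4)$. It follows that $-i\psi(A^*\dot A)\ge0$.

By Thm.~1 and local normality, the time translations are strongly continuous in the GNS representation. The smooth local elements, which include all time averages of local ones with test functions, generate a dense invariant subspace of the domain of the generator. This subspace is a core, and we have shown that the generator is positive on it. \QED

\state{Theorem 2}{Let $B$ be a two-dimensional local conformal net whose conformal Hamiltonian has compact resolvent, and let $v$ be as in (\ref{v}). For every $\lambda\in\RR$, the net $B_\lambda$ has a locally normal Poincar\'e invariant state $\omega_\lambda$. In its GNS representation, $\beta$ is implemented by a strongly continuous unitary representation whose energy-momentum spectrum lies in the closed forward light cone. There are constants $k_\pm>0$ such that
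\begin{equation}\label{vev}
\Phi(\omega_\lambda)=\mp k_\pm|\lambda|^{d/(2-d)}\qquad\hbox{for}\quad\pm\lambda>0 .
\end{equation}}

\pf By Lemmas 6 and 7 and the Markov--Kakutani theorem, the boosts have a fixed point $\omega_\lambda$ in $\GG_0$. Strong continuity follows from Thm.~1, Lemma~5 and local normality. The spectrum is Lorentz invariant and has positive energy by Lemma~8, so it lies in the forward cone.

By (\ref{virial}), $\min\EE=(1-\frac d2)\lambda\Phi(\omega_\lambda)$. Since $\EE_\lambda(\psi\circ\delta_s)=s^2\EE_{\lambda s^{d-2}}(\psi)$, the minimum is proportional to $|\lambda|^{2/(2-d)}$ for each sign of $\lambda$. By App.~C, for $\lambda\ne0$ there is $\psi\in\St$ with $\lambda\Phi(\psi)<0$. Then $\EE(\psi\circ\delta_s)<0$ for small $s$. So the minimum is negative, and (\ref{vev}) follows. \QED

\noindent{\bf Remark:} The state $\omega_\lambda$ may be a mixture of phases. By Lemmas 7 and 8, every state in $\GG_0$ satisfies the spectrum condition. The set $\GG_0$ is a face of the translation invariant states, so its extreme points are ergodic, and by locality they have a unique vacuum vector. In these pure phases, the intersections of wedge algebras form a local net containing $B_\lambda$, which is Poincar\'e covariant by Borchers' theorem \cite{Bo}. We do not show that its boosts agree with $\beta$.

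\section{Conclusion}

We have constructed the quantum field theory with Hamiltonian (\ref{formal}) for every two-dimensional conformal net with discrete spectrum, every scalar field of dimension $0<d<1$, and every coupling. The perturbed theory and the CFT share their time-zero algebras, on which the new vacuum is normal. They differ in the action of the Poincar\'e group and in the ground state, and the condensate (\ref{vev}) exhibits the new scale.

One estimate, Prop.~1, controls both ends of the construction. At short distances it yields the energy bound for the perturbing field. At large distances it prevents states of bounded energy density from leaving the local representation of the CFT.

Two questions remain. For $1\le d<2$ the form bound fails and the Hamiltonian has to be renormalized. And we have no information on the particle spectrum. In particular, the mass gap expected in many of these models is not established here.

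\appendix

\section{Removing the energy outside an interval}

We prove (\ref{opt}). Choose a M\"obius coordinate $u$ in which $q\partial_x=\partial_u$. Then $I_0$ is a halfline, and $1-\chi$ has compact support in the opposite open halfline $\Lambda$. Suppose that $w>0$ is smooth, that $w-1$ has compact support in $\Lambda$, and that
\begin{equation}\label{length}
\int(w\inv-1)\,du=0 .
\end{equation}
Then $w=\gamma'\circ\gamma\inv$ for a diffeomorphism $\gamma$ with compact support in $\Lambda$. By (\ref{trafo}) and M\"obius covariance,
\[
U_\pm(\gamma)YU_\pm(\gamma)^*=T_\pm(wq)+\frac{c_\pm}{48\pi}\int\frac{(\partial_uw)^2}{w}\,du .
\]
Take a test function $h\ge0$ on $\Lambda$ with $\int h=1$, and put
\[
w=\chi+\eps(1-\chi)+\frac{\mu_n}{n}\,h(u/n),\qquad0<\eps<1 .
\]
For large $n$ the last term is supported where $\chi=1$. It contributes $-\int\mu_nh/(1+\mu_nh/n)$ to (\ref{length}), so this condition can be met with a bounded sequence $\mu_n\ge0$.

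For $\xi\in\DD$, the expectation value of $T_\pm$ is a smooth function in the circle picture. The last term of $w$ therefore contributes $O(1/n)$ to $(\xi,T_\pm(wq)\xi)$, and it contributes $O(1/n^3)$ to the integral. The rest of the integral is at most $\int(\partial_u\chi)^2/\chi\,du<\infty$, for every $\eps$. Letting $n\to\infty$ and then $\eps\to0$ gives (\ref{opt}).

\section{The speed of propagation}

We prove Lemma~3(iii) by the iteration of Lieb and Robinson \cite{LiR}. Let $s<t$; the other case is symmetric. Let $X$ commute with $B(I^{t-s+\eps})$, and put $c(A,t)=\|[V^r_g(t,s)^*AV^r_g(t,s),X]\|$.

Differentiate $[V^r_g(u,s)^*\alpha_{t-u}(A)V^r_g(u,s),X]$ with respect to $u$. Only the terms $\tau_x(\phi_r)$ with $\mathrm{dist}(x,I)\le t-u+r$ contribute. By the Jacobi identity, the derivative is the sum of a commutator term, which preserves the norm, and a source term. This gives
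\[
c(A,t)\le\|[\alpha_{t-s}(A),X]\|+2\|A\|\,\|g\|_\infty\int_s^tdu\int_{\mathrm{dist}(x,I)\le t-u+r}c(\tau_x(\phi_r),u)\,dx .
\]
Iterate this inequality. Each step gains at most $2r$ over free propagation, so the free terms vanish for $k=\lfloor\eps/2r\rfloor$ steps. What remains is an integral over chains of $k$ points with decreasing times $u_j$ and $|x_j-x_{j-1}|\le u_{j-1}-u_j+2r$. By the inequality of the arithmetic and geometric means, their volume is at most
\[
C\,\frac{(t-s)^k}{k!}\Big(\frac{2(t-s)}{k-1}+4r\Big)^{k-1}\le r\inv(Cr^2)^k .
\]
Since $\|\phi_r\|=r^{-d}\|a\|$, we find
\begin{equation}\label{lr}
c(A,t)\le r\inv(Cr^{2-d})^k\,\|A\|\,\|X\| .
\end{equation}
This vanishes faster than any power of $r$, uniformly for bounded times. Hence $V_g(t,s)^*AV_g(t,s)\in B(I^{t-s+\eps})$ for every $\eps>0$, which proves the first claim.

The regularized evolutions of $A$ for $g$ and $g+h$ differ in norm by at most
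\[
\int_s^tdu\int dx\,|h(u,x)|\;\big\|[\tau_x(\phi_r),V^r_g(t,u)^*AV^r_g(t,u)]\big\| .
\]
Under the stated condition on $\supp h$, this tends to zero by (\ref{lr}).

\section{The field and its condensate}

We first identify $\phi$. The contractions (\ref{Cx}) are strongly continuous in $x$, and $C_x=2^{-L}$ at $x=0$. For $\supp f\subset[-\frac14,\frac14]$, Lemma~1 gives
\[
\lim_{r\to0}\iota(\phi_r(f))=v_f:=2^d\int f(x)\,C_xv\,dx ,
\]
and $v_f\to v$ as $f$ runs through an approximate $\delta$-function at 0. For $\eta\in\QQ\cap M'\Omega$ we have $(\eta,\phi(f)\Omega)=(\Delta^{-1/4}\eta,v_f)$. These vectors $\Delta^{-1/4}\eta$ are dense, because the $\alpha_t$-smooth elements of $M'$ are weakly dense in $M'$. This is the state-field correspondence $\Delta^{1/4}\phi(0)\Omega=v$. In particular, $\phi(f)\Omega\ne0$ for some test function $f$.

\medskip

We now show that $\Phi$ takes both signs on $\St$. For a real test function $h$ on spacetime, put $A_r=\int h(t,x)\,\alpha_t\tau_x(\phi_r)\,dt\,dx$. By Cor.~2 and integration by parts in $t$, both $A_r\Omega$ and $H_0A_r\Omega$ converge in $\QQ^*$. Hence $A_r\Omega$ converges in $\QQ$, to $\Phi_0(h)\Omega$.

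The resulting two-point function is nonzero. It is Poincar\'e invariant by Prop.~3(i), and homogeneous of degree $-2d$ by construction. Its spectral measure is therefore (\ref{KL}), with a positive constant. The space integral of the commutator function at time $t>0$ is then a nonzero multiple of
\[
\int_0^\infty E^{2d-2}\sin(Et)\,dE=C_d\,t^{1-2d},\qquad C_d>0\quad(0<d<1).
\]

Take $h\ge0$ nonzero and supported in $O_I\cap\{t>0\}$, and choose $f$ and $\ell$ as in Lemma~8. For small $r$, the operator $A=A_r\in B(I)$ is selfadjoint and bounded on $\QQ$, and $(\Omega,[\phi(f),A]\Omega)\ne0$. Apply (\ref{trial}) to the conformal vacuum, with $\Gamma_0(X)=e^{-i\eps A}Xe^{i\eps A}$. This gives $\psi'\in\St$. Since $(\Omega,a\Omega)=(\Omega,v)=0$, we have $(\Omega,\phi(f)\Omega)=0$, and so
\[
\ell\,\Phi(\psi')=i\eps\,(\Omega,[\phi(f),A]\Omega)+O(\eps^2).
\]
This has either sign, according to the sign of $\eps$.

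\end{document}
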